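\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\newcommand{\erh}{Erd\H{o}s--Hajnal}

\begin{document}

\title{Fractionally colouring $P_5$-free graphs with $\omega^2$ colours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nguyen proved that $\abs G\le\alpha(G)\omega(G)^d$ for some constant $d$ and all graphs $G$ with no induced five-vertex path $P_5$. We give a short, self-contained proof with $d=2$, the best possible exponent. It also shows that these graphs have fractional chromatic number at most $\omega(G)^2$. The proof is an induction on vertex-weighted graphs, using a version of Hall's theorem for modules and the Cauchy--Schwarz inequality. The \erh{} property of $P_5$ is not assumed, and follows with exponent $1/3$.
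\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Graphs are finite and simple throughout. We write $\abs G$, $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the number of vertices, the stability number, the clique number and the chromatic number of a graph $G$. We call $G$ \emph{$H$-free} if none of its induced subgraphs is isomorphic to $H$. Gy\'arf\'as~\cite{gyarfas75} and Sumner~\cite{sumner} conjectured that excluding a forest bounds $\chi$ by a function of $\omega$. The polynomial form of their conjecture reads:

\begin{conjecture}\label{conj:pgs}
If $T$ is a forest, then $\chi$ is bounded by a fixed power of $\omega$ on the class of $T$-free graphs.
\end{conjecture}

Since $\abs G\le\alpha(G)\chi(G)$, this would bound $\abs G/\alpha(G)$ by the same power of $\omega(G)$. Nguyen~\cite{frac} established this consequence for the five-vertex path $P_5$: for some $d\ge2$, all $P_5$-free graphs $G$ have $\abs G\le\alpha(G)\omega(G)^d$. He remarked that his method was unlikely to reach $d\le10$, but that the statement might hold with $d=2$. We give a short proof of his theorem, with this exponent.

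\begin{theorem}\label{thm:main}
If $G$ is $P_5$-free, then $\abs G\le\alpha(G)\omega(G)^2$.
\end{theorem}

As noted in~\cite{frac}, no smaller exponent works. Kim~\cite{kim} showed that there are $n$-vertex graphs with $\alpha\le2$ and $\omega=O(\sqrt{n\log n})$, and these are $P_5$-free because $\alpha(P_5)=3$.

The \emph{fractional chromatic number} $\chi^*(G)$ is the least total of nonnegative weights on the stable sets of $G$ such that the sets containing any given vertex have total weight at least one. The same proof gives:

\begin{theorem}\label{thm:frac}
If $G$ is $P_5$-free, then $\chi^*(G)\le\omega(G)^2$.
\end{theorem}

\subsection{Background and discussion}
Erd\H os and Hajnal~\cite{eh} conjectured that for each graph $H$, every $H$-free graph $G$ has a clique or stable set of size at least $\abs G^c$, where $c>0$ depends only on $H$. Nguyen, Scott and Seymour~\cite{nss} proved the case $H=P_5$ by iterative sparsification. Their result has since been extended to all paths by Huang, Zhou and Zhou~\cite{hzz} and, independently, by Nguyen~\cite{paths}. Theorem~\ref{thm:main} gives the case $H=P_5$ at once, with $c=1/3$.

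The argument of~\cite{frac} takes the theorem of~\cite{nss} as an input. It also uses R\"odl's theorem~\cite{rodl}, a theorem of Bousquet, Lagoutte and Thomass\'e~\cite{blt} on sparse graphs, and the comb lemma of Chudnovsky, Scott, Seymour and Spirkl~\cite{csss}. These are combined through a density increment and an iterated decomposition along cutsets. Nguyen~\cite{poly} later proved Conjecture~\ref{conj:pgs} for $P_5$. That gives a second proof of the bound $\alpha(G)\omega(G)^d$, but one that again rests on~\cite{nss}. Our proof of Theorem~\ref{thm:main} uses none of these results. Its reweighting step is fractional, however, and we do not recover the bound on $\chi$ from~\cite{poly}.

Several ingredients have earlier sources.
\begin{itemize}
\item The closest argument is Wagon's proof~\cite{wagon} that $\chi\le\binom{\omega+1}{2}$ for graphs with no induced two-edge matching. Like him, we fix a maximum clique and consider the common nonneighbours of each pair of its vertices.
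\item Chudnovsky and Safra~\cite{bull} proved the \erh{} conjecture for the bull by strengthening it to a bound on a sum of squared vertex weights. Theorem~\ref{thm:weighted} is a strengthening of a similar kind.
\item Our only use of $P_5$, Lemma~\ref{lem:module}, is a form of the folklore observation recorded in~\cite[Section~2.2]{poly}, which is also used in~\cite{frac,nss}.
\item Lemma~\ref{lem:hall} extends the fractional form of Hall's theorem~\cite{hall}. Its proof adapts the scaling approach to bipartite matching; see~\cite{lsw} and especially the proportional allocation algorithm of~\cite{azm}. We combine this with the standard exchange of cliques inside a module, as in~\cite{cs}.
\end{itemize}
As far as we know, Lemma~\ref{lem:hall}, the induction based on it, and the exponent $2$ are new.

\section{Notation and proof ideas}\label{sec:ideas}

Let $G$ be a graph. For $S\subseteq V(G)$, we denote by $G[S]$ the subgraph induced on $S$, and we identify components with their vertex sets. A \emph{module} of $G$ is a set $A\subseteq V(G)$ such that each vertex outside $A$ is adjacent to all or none of $A$. For $v\in V(G)$, let $M_v$ be the set of vertices of $G$ not adjacent to $v$; note that $v\in M_v$.

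A \emph{weighting} of $G$ is a function $x\colon V(G)\to[0,\infty)$, and we use the same letter for its restrictions to induced subgraphs. Put $x(S):=\sum_{w\in S}x(w)$. Let $\omega(G,x)$ and $\alpha(G,x)$ be the maximum of $x(S)$ over the cliques and over the stable sets $S$ of $G$, respectively. The statement that we prove by induction is:

\begin{theorem}\label{thm:weighted}
For all weightings $x,y$ of a $P_5$-free graph $G$,
\[
\sum_{w\in V(G)}y(w)\,x(w)^2\le\alpha(G,y)\,\omega(G,x)^2.
\]
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:frac}, assuming Theorem~\ref{thm:weighted}]
Taking $x\equiv1$ gives $y(V(G))\le\alpha(G,y)\,\omega(G)^2$ for every weighting $y$. The case $y\equiv1$ is Theorem~\ref{thm:main}. Theorem~\ref{thm:frac} follows because, by linear programming duality, $\chi^*(G)$ is the maximum of $y(V(G))$ over the weightings $y$ with $\alpha(G,y)\le1$.
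\end{proof}

The weighting $y$ never changes in the proof, so a reader interested only in Theorem~\ref{thm:main} may take $y\equiv1$. What matters is the freedom to change $x$.

Here is the plan. Fix a clique $K$ of maximum $x$-weight and a vertex $v\in K$. We split the restriction of $x$ to $M_v$ into pieces, one for each $u\in K$. The piece for $u$ is supported on $M_u\cap M_v$ and gives each clique weight at most $x(u)$. The maximality of $K$ supplies a Hall-type condition for such a splitting. Section~\ref{sec:hall} shows that this condition is sufficient for families of modules, and excluding $P_5$ makes each component of $G[M_u\cap M_v]$ a module of $G[M_v]$.

In Section~\ref{sec:proof} we apply induction to each piece, recombine the pieces by Cauchy--Schwarz, and sum over $v$. This returns exactly the bound being proved. So the clique number need not decrease, and we can induct on the number of vertices.

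\section{Hall's theorem for modules}\label{sec:hall}

This section proves the splitting lemma, which holds for all graphs. In a complete graph every set is both a clique and a module, and there the lemma is the fractional form of Hall's theorem.

\begin{lemma}\label{lem:hall}
Let $x$ be a positive weighting of a graph $F$. Let $(A_i:i\in I)$ be a finite family of modules of $F$, not necessarily distinct, and let $c_i>0$ for $i\in I$. Suppose that
\begin{equation}\label{eq:hall}
x(Q)\le\sum_{i:\,A_i\cap Q\ne\emptyset}c_i\qquad\text{for every clique $Q$ of $F$.}
\end{equation}
Then $x=\sum_{i\in I}f_i$, where each $f_i$ is a weighting that vanishes outside $A_i$ and satisfies $\omega(F,f_i)\le c_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:hall} for one-vertex cliques, every vertex lies in some $A_i$. Given positive numbers $(\lambda_i:i\in I)$, we can therefore define
\[
z(w):=\frac{x(w)}{\sum_{i:\,w\in A_i}\lambda_i},
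\qquad
f_i(w):=\begin{cases}\lambda_i z(w)&\text{if }w\in A_i,\\0&\text{otherwise.}\end{cases}
\]
Then $\sum_i f_i=x$. Whatever the $\lambda_i$ are, the following holds.

\begin{claim}\label{claim:heaviest}
If $Q$ is a clique of maximum $z$-weight and $Q$ meets $A_i$, then $f_i(Q)=\omega(F,f_i)$.
\end{claim}

\begin{subproof}
Each vertex of $Q\setminus A_i$ has a neighbour in the module $A_i$, and so is adjacent to all of $A_i$. Hence $(Q\setminus A_i)\cup(Q'\cap A_i)$ is a clique for every clique $Q'$. The choice of $Q$ gives $z(Q'\cap A_i)\le z(Q\cap A_i)$, and so $f_i(Q')\le f_i(Q)$. This proves Claim~\ref{claim:heaviest}.
\end{subproof}

It suffices to find, for each $\theta>1$, numbers $\lambda_i$ such that $\omega(F,f_i)\le\theta^2c_i$ for all $i$. Indeed, since $0\le f_i\le x$, we can then let $\theta\to1$ and take a limit of $(f_i:i\in I)$ along a subsequence.

Fix $\theta>1$ and start with all $\lambda_i=1$. While some $i$ has $\omega(F,f_i)>\theta^2c_i$, choose one such $i$, divide $\lambda_i$ by $\theta$, and recompute $z$ and all the $f_j$. No value of $z$ decreases in this step. So the step leaves $\omega(F,f_i)>\theta c_i$, and does not decrease $\omega(F,f_j)$ for any $j\ne i$. Consequently
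\begin{equation}\label{eq:stay}
\omega(F,f_i)>\theta c_i\qquad\text{at all times after $i$ is first chosen.}
\end{equation}

Suppose that the process never stops, and let $J\ne\emptyset$ be the set of indices chosen infinitely often. Then $\lambda_j\to0$ for $j\in J$, while the other $\lambda_i$ are eventually constant. Let $B:=\bigcup_{i\in I\setminus J}A_i$. For $w\in B$ the denominator of $z(w)$ stays bounded away from zero, so there is a constant $\beta$ with $z(B)\le\beta$ at all times. By \eqref{eq:stay}, at a sufficiently late time we have
\begin{equation}\label{eq:late}
\omega(F,f_j)>c_j+\lambda_j\beta\qquad\text{for all }j\in J.
\end{equation}

At such a time, let $Q$ be a clique of maximum $z$-weight, and let $R:=Q\setminus B$. For any $j\in J$ we have $\lambda_jz(Q)\ge\omega(F,f_j)>\lambda_j\beta$. Thus $z(Q)>z(B)$, and $R$ is nonempty. If $A_j$ meets $R$, then $j\in J$ by the definition of $B$, and Claim~\ref{claim:heaviest} and \eqref{eq:late} give
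\[
f_j(R)\ge f_j(Q)-\lambda_jz(B)\ge\omega(F,f_j)-\lambda_j\beta>c_j.
\]
There is at least one such $j$. Summing over all of them yields $x(R)>\sum_{j:\,A_j\cap R\ne\emptyset}c_j$, contrary to \eqref{eq:hall}. Hence the process stops, which proves Lemma~\ref{lem:hall}.
\end{proof}

\section{Averaging over a heaviest clique}\label{sec:proof}

We first record where the modules come from.

\begin{lemma}\label{lem:module}
Let $u,v$ be equal or adjacent vertices of a $P_5$-free graph $G$. Then every component $C$ of $G[M_u\cap M_v]$ is a module of $G[M_v]$.
\end{lemma}

\begin{proof}
Suppose that $p\in M_v\setminus C$ has both a neighbour and a nonneighbour in $C$. Since $G[C]$ is connected, it has an edge $qr$ with $p$ adjacent to $q$ and not to $r$. As $C$ is a component, $p\notin M_u$. Thus $p$ is adjacent to $u$ and not to $v$, so $u\ne v$. Each of $p,q,r$ has a neighbour in $C$, while $u$ and $v$ have none. Hence the five vertices are distinct, and $v\text-u\text-p\text-q\text-r$ is an induced path. This contradiction proves Lemma~\ref{lem:module}.
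\end{proof}

We can now carry out the induction.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
We use induction on $\abs G$, for all weightings at once; the case $\abs G=0$ is trivial. A vertex with $x(v)=0$ contributes nothing to the left side, so we may delete it and apply induction. We may do the same with an isolated vertex $v$, since it contributes at most $y(v)\,\omega(G,x)^2$ and its deletion lowers $\alpha(G,y)$ by exactly $y(v)$. So we assume that $x$ is positive and that $M_v\ne V(G)$ for every vertex $v$.

Let $K$ be a clique with $x(K)=\omega(G,x)$. For any clique $Q$, the vertices $u\in K$ with $M_u\cap Q=\emptyset$ lie outside $Q$, and together with $Q$ they form a clique. That clique has weight at most $x(K)$, and so
\begin{equation}\label{eq:max}
x(Q)\le\sum_{u\in K:\,M_u\cap Q\ne\emptyset}x(u).
\end{equation}
For $w\in V(G)$, define
\[
t(w):=\sum_{u\in K:\,w\in M_u}x(u).
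\]
Taking $Q=\{w\}$ in \eqref{eq:max} shows that $t(w)\ge x(w)>0$.

\begin{claim}\label{claim:local}
For every $v\in K$,
\[
\sum_{w\in M_v}\frac{y(w)\,x(w)^2}{t(w)}\le\alpha(G,y)\,x(K).
\]
\end{claim}

\begin{subproof}
Let $F:=G[M_v]$. Let $I$ be the set of pairs $(u,C)$ where $u\in K$ (possibly $u=v$) and $C$ is a component of $G[M_u\cap M_v]$. Put $A_{(u,C)}:=C$ and $c_{(u,C)}:=x(u)$. These sets are modules of $F$ by Lemma~\ref{lem:module}, and \eqref{eq:hall} holds by \eqref{eq:max}. Let $f_{(u,C)}$ be the weightings given by Lemma~\ref{lem:hall}, and set $f_u:=\sum_Cf_{(u,C)}$ for $u\in K$.

Then $\sum_{u\in K}f_u=x$ on $M_v$, and $f_u$ vanishes outside $M_u$. A clique meets at most one component of $G[M_u\cap M_v]$, so $\omega(F,f_u)\le x(u)$. Since $\abs F<\abs G$, the induction hypothesis gives
\begin{equation}\label{eq:ind}
\sum_{w\in M_v}y(w)\,f_u(w)^2\le\alpha(F,y)\,\omega(F,f_u)^2\le\alpha(G,y)\,x(u)^2.
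\end{equation}
For $w\in M_v$, the Cauchy--Schwarz inequality gives
\[
x(w)^2=\Bigl(\sum_{u\in K:\,w\in M_u}f_u(w)\Bigr)^2\le t(w)\sum_{u\in K}\frac{f_u(w)^2}{x(u)}.
\]
Multiplying by $y(w)/t(w)$, summing over $w\in M_v$, and applying \eqref{eq:ind}, we obtain
\[
\sum_{w\in M_v}\frac{y(w)\,x(w)^2}{t(w)}
\le\sum_{u\in K}\frac1{x(u)}\sum_{w\in M_v}y(w)\,f_u(w)^2
\le\alpha(G,y)\sum_{u\in K}x(u).
\]
This proves Claim~\ref{claim:local}.
\end{subproof}

Finally, the definition of $t$ and Claim~\ref{claim:local} give
\[
\sum_{w\in V(G)}y(w)\,x(w)^2
=\sum_{v\in K}x(v)\sum_{w\in M_v}\frac{y(w)\,x(w)^2}{t(w)}
\le\alpha(G,y)\,x(K)^2.
\]
Since $x(K)=\omega(G,x)$, this proves Theorem~\ref{thm:weighted}.
\end{proof}

\end{document}
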